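# The low Mach number limit of non-isentropic flow on the torus for generic ill-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Euler equations of a polytropic gas on $\mathbb T^d$, $d\ge2$, with entropy variations and acoustic waves of order one. For a dense $G_\delta$ set of initial data we prove that the low Mach number limit exists on the whole interval of uniform existence. The acoustic eigenvalues never cross, every wave action is conserved, and the limit is the unique solution of an incompressible system forced by the sound field. This justifies the generic limit derived formally by Métivier and Schochet. An example shows that genericity cannot be dropped. For ideal magnetohydrodynamics we obtain short-time convergence for a dense set of data. The main new tool is an infinite-dimensional substitute for Liouville's theorem.

## 1. Introduction

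### 1.1. The problem

Consider a polytropic gas with exponent $\gamma>1$ and Mach number $\epsilon$ on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge2$. Put $\kappa=\gamma-1$ and write the pressure and density as
$$p=\gamma^{-1}(1+\kappa\epsilon q)^{\gamma/\kappa},\qquad \rho=b^{-1}(1+\kappa\epsilon q)^{1/\kappa}.$$
Then $b$ is a function of the entropy. With $D_t=\partial_t+u\cdot\nabla$, the Euler equations become
$$D_tq+(\epsilon^{-1}+\kappa q)\operatorname{div}u=0,\qquad D_tu+\epsilon^{-1}b\nabla q=0,\qquad D_tb=0.\tag{E}$$

Fix an integer $s>d/2+2$ and write $\|\cdot\|_k$ for the $H^k$ norm. The phase space is
$$\mathcal X=\{U=(q,u,b)\in H^s:\ b>0\}.$$
No smallness or preparation of the data is assumed.

Sound waves are governed by $L=L_b=-\operatorname{div}(b\nabla\,\cdot)$, acting on functions of mean zero. Let $0<\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues, $\omega_j=\sqrt{\lambda_j}$, and $\phi_j$ real $L^2$-orthonormal eigenfunctions. Decompose
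$$u=v+b\nabla\psi,\qquad \operatorname{div}v=0,\qquad \int\psi=0.$$
With $q_j=\int q\phi_j$ and $\psi_j=\int\psi\phi_j$, the *wave actions* are
$$I_j(U)=\tfrac12\big(\omega_j^{-1}q_j^2+\omega_j\psi_j^2\big).$$

For constants $I_j\ge0$, the *averaged system* is
$$\begin{gathered}\partial_tb+v\cdot\nabla b=0,\qquad \operatorname{div}v=0,\\ b^{-1}(\partial_tv+v\cdot\nabla v)+\nabla\pi=K\nabla b,\qquad K=\sum_{j\ge1}\frac{I_j}{2\omega_j}|\nabla\phi_j|^2,\end{gathered}\tag{A}$$
where $\omega_j,\phi_j$ belong to $L_{b(t)}$. A solution on $[0,T]$ is a pair $(b,v)\in L^\infty(0,T;H^s)\cap C([0,T];H^{s-1})$ that satisfies (A) for some measurable choice of eigenbasis.

### 1.2. Previous results

The limit $\epsilon\to0$ is classical for well-prepared data [14] and for isentropic periodic flow [15]. For general data, Métivier and Schochet [12] proved $\epsilon$-independent bounds on $\mathbb R^d$ and $\mathbb T^d$. They also proved convergence on $\mathbb R^d$, where sound disperses. Alazard [2] treated exterior domains.

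On the torus sound does not disperse, and its frequencies depend on the unknown $b(t)$. They can cross ($\omega_j=\omega_k$) or resonate ($\omega_j+\omega_k=\omega_l$), and both events can transfer action between modes. Métivier and Schochet [13] proved a generic averaging theorem for ODEs, including certain Fourier truncations of the Euler equations. They also proved convergence for $d=1$. For the full equations with $d\ge2$ they derived the generic limit formally; see also [4]. System (A) is the analogue of the Takens limit of a strongly constrained mechanical system [3], a viewpoint recently developed by Drivas and Glukhovskiy [5].

For magnetohydrodynamics (MHD), Jiang, Ju and Li treated well-prepared data with small entropy variations in [9], and general data on $\mathbb R^d$ in [10]. In [10] they record the limit on $\mathbb T^d$, $d\ge2$, as open for both Euler and MHD. I know of no earlier generic convergence theorem for (E) on $\mathbb T^d$ with $d\ge2$.

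### 1.3. Results

Let $\mathcal U_{T,M}$ be the interior of the set of data whose solutions of (E) exist on $[0,T]$ and satisfy $\|U(t)\|_s\le M$ for all $\epsilon\le1/M$. Set
$$T^*(U_0)=\sup\{T:\ U_0\in\mathcal U_{T,M}\text{ for some }M\}.$$
The uniform existence theorem of [12] says that $T^*(U_0)$ has a positive lower bound depending only on $\|U_0\|_s$ and $\min b_0$.

**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that the following holds for every $U_0\in\mathcal G$ and $0<T<T^*(U_0)$.*

*(a) System (A), with $I_j=I_j(U_0)$ and data $(b_0,v_0)$, has exactly one solution $(b,v)$ on $[0,T]$. The spectrum of $L_{b(t)}$ is simple for every $t\in[0,T]$.*

*(b) Let $U_0^\epsilon\to U_0$ in $H^s$, at any rate. Then the corresponding solutions of (E) satisfy, without extraction of subsequences,*
$$(b^\epsilon,v^\epsilon)\to(b,v)\quad\text{in }C([0,T];H^\sigma)\text{ for all }\sigma<s,$$
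$$u^\epsilon\overset{*}{\rightharpoonup}v\quad\text{in }L^\infty(0,T;H^s),\qquad \sup_{t\le T}\sum_j|I_j(U^\epsilon(t))-I_j(U_0)|\to0 .$$

*(c) The force $K\nabla b$ is not a gradient at $t=0$. Hence the limit does not solve the usual inhomogeneous incompressible Euler equations.*

**Theorem 2.** *There are a smooth $U_0\in\mathcal X$ and data $U_0^\epsilon\to U_0$ in $H^s$ such that $(b^\epsilon,u^\epsilon)$ has no distributional limit on $(0,T)\times\mathbb T^d$ for any $0<T<T^*(U_0)$.*

For ideal MHD, the right side of the momentum equation in (E) becomes
$$b\,\vartheta(\epsilon q)\big(H\cdot\nabla H-\tfrac12\nabla|H|^2\big),$$
where $D_tH=H\cdot\nabla u-H\operatorname{div}u$ and $\operatorname{div}H=0$. Here $\vartheta(z)=(1+\kappa z)^{-1/\kappa}$, but any smooth $\vartheta$ with $\vartheta(0)=1$ is allowed. See [10] for uniform bounds.

**Theorem 3.** *Suppose that $L_{b_0}$ has simple spectrum and no resonance, and that only finitely many $I_j(U_0)$ are nonzero. Such $U_0$ are dense in $\mathcal X$. Consider MHD solutions that are bounded in $H^s$ on a common time interval and whose data converge in $H^s$ to $(U_0,H_0)$.*

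*Then, for some $T_0>0$, $(b^\epsilon,v^\epsilon,H^\epsilon)$ converges in $C([0,T_0];H^{s-1})$. The limit $(b,v,B)$ is the unique solution of (A) with $B\cdot\nabla B$ added to the force, coupled to $\partial_tB+v\cdot\nabla B=B\cdot\nabla v$.*

Genericity in Theorem 1 is in the sense of Baire category. I do not prove an almost-everywhere version, nor the analogue of Theorem 1 with $H\ne0$.

### 1.4. Method

We first consider data with finitely many excited modes. If their averaged orbit avoids crossings and passes through resonances transversally, an energy estimate shows that the remaining modes stay unexcited (§5). This convergence is stable under perturbation of the data. Baire's theorem therefore gives Theorem 1 once such data are known to be dense (§6).

Density is the main difficulty. Crossings have codimension two (§2), but (A) is singular exactly there, so transversality theory does not apply. In finite dimensions one would use Liouville's theorem, as in [1]. In §3 we construct measures that replace the Liouville measure, and in §4 we use them to avoid crossings.

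## 2. Crossings and resonances

Let $\mathcal B=\{b\in H^s:b>0\}$. For $b\in\mathcal B$, elliptic regularity gives $\phi_j\in H^{s+1}\subset C^3$. For $f$ of mean zero it gives
$$\|f\|_k^2\simeq\sum_j\lambda_j^k\Big(\int f\phi_j\Big)^2,\qquad 0\le k\le s+1.\tag{2.1}$$

We use standard perturbation theory [11]. Fix an eigenspace of $L_{b_*}$ with orthonormal basis $(\chi_i)$. For $b$ near $b_*$ in $C^0$, the corresponding eigenvalues are those of a symmetric matrix $\mathsf M(b)$ that is smooth in $b$, and
$$D\mathsf M_{ik}(b_*)\beta=\int\beta\,\nabla\chi_i\cdot\nabla\chi_k .$$

A simple eigenpair $(\lambda,\phi)$ depends smoothly on $b$, both from $C^0$ to $\mathbb R\times H^1$ and from $H^k$ to $\mathbb R\times H^{k+1}$ for $k=s-1,s$. The derivative $\phi'=D\phi(b)\beta$ is orthogonal to $\phi$ and satisfies
$$(L-\lambda)\phi'=\operatorname{div}(\beta\nabla\phi)+\phi\int\beta|\nabla\phi|^2,\qquad \|\phi'\|_1\le C\|\beta\|_0.\tag{2.2}$$

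Take $\beta_n=\eta(x)\cos(n\xi\cdot x)$ with $\eta$ smooth and $\xi\in\mathbb Z^d\setminus\{0\}$, and put $e=\xi/|\xi|$. As $n\to\infty$,
$$\nabla\big(D\phi(b)\beta_n\big)=-\beta_nb^{-1}(e\cdot\nabla\phi)\,e+o(1)\quad\text{in }L^2.\tag{2.3}$$
Indeed, $-\eta\sin(n\xi\cdot x)(e\cdot\nabla\phi)/(n|\xi|b)$ tends to zero in $L^2$ and solves (2.2) up to an error that tends to zero in $H^{-1}$.

**Definition.** A subset of $\mathcal B$ is *thin* if it is a countable union of sets $\Sigma$ with the following property. Each $b_*\in\Sigma$ has a $C^0$-neighbourhood carrying a smooth $\mathbb R^2$-valued map $y$ that vanishes on $\Sigma$, and $Dy(b_*)$ is given by two linearly independent $L^2$ functions.

Put $f_{jkl}=\omega_j+\omega_k-\omega_l$, where $j=k$ is allowed.

**Lemma 2.1.** *The following sets are thin:*

*(a) the set of $b$ for which $L_b$ has a multiple eigenvalue;*

*(b) the set of $b$ with simple spectrum such that $f_{jkl}(b)=0$ and $Df_{jkl}(b)=0$ for some $j,k,l$.*

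For related non-crossing rules for Riemannian metrics, see [7] and its references.

*Proof of (a).* For a multiple eigenvalue $\lambda$, fix the index sets $\{i:\lambda_i=\lambda\}$ and $\{i:\lambda_i=2\lambda\}$. This gives countably many sets $\Sigma$.

Let $b_*\in\Sigma$, and let $\phi,\chi$ be the first two vectors of an orthonormal basis of the $\lambda$-eigenspace. If $|\nabla\phi|^2-|\nabla\chi|^2$ and $\nabla\phi\cdot\nabla\chi$ are independent, take $y=(\mathsf M_{11}-\mathsf M_{22},\mathsf M_{12})$.

Otherwise a rotation of $(\phi,\chi)$ gives $\nabla\phi\cdot\nabla\chi\equiv0$. Then $L(\phi\chi)=2\lambda\phi\chi$, and $\phi\chi\not\equiv0$ by unique continuation. Let $\mathsf M'$ be the matrix for $2\lambda$, with first basis vector proportional to $\phi\chi$. Take
$$y=(\mathsf M_{11}-\mathsf M_{22},\ \mathsf M'_{11}-2\mathsf M_{11}).$$
It suffices to show that $|\nabla\phi|^2$, $|\nabla\chi|^2$ and $|\nabla(\phi\chi)|^2$ are independent. A linear relation between them reads
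$$(c\chi^2-c_1)|\nabla\phi|^2+(c\phi^2-c_2)|\nabla\chi|^2\equiv0.\tag{2.4}$$

The set where $|\phi|$ is maximal is invariant under the flow of $\nabla\chi$. At a point $x_0$ that maximizes $\chi$ on this set, both gradients therefore vanish. Let $A,B$ be the Hessians of $\phi,\chi$ at $x_0$. The matrix $A$ is semidefinite, and $A\ne0$ because $b\operatorname{tr}A=-\lambda\phi(x_0)$.

Expanding $\nabla\phi\cdot\nabla\chi=0$ gives $AB+BA=0$. Diagonalizing the semidefinite matrix $A$, we deduce $AB=0$. Expanding (2.4) gives
$$(c\chi(x_0)^2-c_1)A^2+(c\phi(x_0)^2-c_2)B^2=0 .$$
Multiplication by $A$ shows that $c_1=c\chi(x_0)^2$.

Suppose $c_1\ne0$. Then $\chi(x_0)\ne0$, so $B\ne0$, and hence $c_2=c\max\phi^2\ne0$. By symmetry $c_1=c\max\chi^2$. The two terms of (2.4) now have the same sign, so both vanish. Thus $\chi$ is a nonzero constant on an open set, which contradicts $L\chi=\lambda\chi$. So $c_1=0$. Likewise $c_2=0$, and then $c=0$.

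*Proof of (b).* Write $f=f_{jkl}=\sum\sigma_i\omega_i$, a sum of three terms with signs $(+,+,-)$. If $D^2f(b)$ has rank at least two, take $y=(Df\,\beta_1,Df\,\beta_2)$ for suitable $\beta_1,\beta_2$.

Suppose instead that the rank is at most one. By (2.2), $D^2f(\beta,\beta)=\pm(\int Y\beta)^2$ with $Y\in L^2$, so $D^2f(\beta_n,\beta_n)\to0$. On the other hand, (2.3) gives
$$D^2f(\beta_n,\beta_n)\to-\frac12\int\frac{\eta^2}{b}\,e\cdot\mathcal Te,\qquad \mathcal T=\sum\frac{\sigma_i}{\omega_i}\nabla\phi_i\otimes\nabla\phi_i .$$
Hence $\mathcal T\equiv0$, and therefore
$$0=\operatorname{div}(b\mathcal T)=-\tfrac12\nabla\sum\sigma_i\omega_i\phi_i^2 .$$
The function $\sum\sigma_i\omega_i\phi_i^2$ has integral $f=0$, so it vanishes identically. Consequently
$$L\sum\sigma_i\omega_i^{-1}\phi_i^2=2\sum\sigma_i\omega_i\phi_i^2-2b\operatorname{tr}\mathcal T=0 .$$
So $\sum\sigma_i\omega_i^{-1}\phi_i^2$ is constant, with integral $\omega_j^{-1}+\omega_k^{-1}-\omega_l^{-1}>0$. But at a zero of $\phi_l$, the identity $\sum\sigma_i\omega_i\phi_i^2=0$ forces $\phi_j=\phi_k=0$. This is a contradiction. ∎

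## 3. A substitute for Liouville's theorem

Let $\Lambda=1-\Delta$, and let $\Pi$ denote the spatial mean. Equip $\mathcal H=H^s(\mathbb T^d;\mathbb R^{2d})$ with the inner product $\int\Lambda^sf\cdot g$. In this section $\|\cdot\|$ is the norm of $\mathcal H$ or the operator norm.

Take the following operators as *generators*:

- the constant matrix units, and multiplication by $\cos x_j$ and $\sin x_j$;
- $\Pi$, and $\partial^\alpha\Lambda^{-1}$ for $|\alpha|\le2$;
- the adjoints of all of these.

For real $\ell\ge1$, let $\mathcal P_\ell$ be the span of products of at most $\ell$ generators. Let $V_\ell\subset\mathcal H$ consist of the trigonometric polynomials with frequencies $\sum|k_j|\le\ell$. For integers $r\ge1$ define
$$|f|_r=\|f\|+\sup_\ell\ell^r\operatorname{dist}(f,V_\ell),\qquad [A]_r=\|A\|+\sup_\ell\ell^r\operatorname{dist}(A,\mathcal P_\ell).$$
The same notation is used after complexification. We have $|f|_r\lesssim\|f\|_{s+r}\lesssim|f|_{r+1}$. Multiplication by a function $g$ satisfies $[g]_r\lesssim\|g\|_{s+r}$.

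**Lemma 3.1.** *There is $\nu\ge1$ with $\dim V_\ell+\dim\mathcal P_\ell\le\ell^\nu$ for $\ell\ge2$. Moreover,*
$$\begin{gathered}{}[AB]_r\le C_r([A]_r\|B\|+\|A\|[B]_r),\qquad |Af|_r\le C_r([A]_r\|f\|+\|A\||f|_r),\\ [A^{-1}]_r\le C(r,\|A\|,\|A^{-1}\|)\,[A]_r .\end{gathered}\tag{3.1}$$

*Proof.* A product of at most $\ell$ generators sends $e^{ik\cdot x}w$ to $\sum_ne^{i(k+n)\cdot x}m_n(k)w$, where $\sum|n_j|\le\ell$. If $\sum|k_j|>\ell$, the entries of $m_n(k)$ are rational functions with common denominator
$$\prod_{\sum|n'_j|\le\ell}(1+|k+n'|^2)^{s\lfloor\ell\rfloor}$$
and numerators of at most the same degree. This degree is polynomial in $\ell$, and so is the number of remaining $k$. The dimension bound follows.

The product estimates follow by approximating each factor at level $\ell/2$, since $\mathcal P_{\ell/2}\mathcal P_{\ell/2}\subset\mathcal P_\ell$ and $\mathcal P_{\ell/2}V_{\ell/2}\subset V_\ell$.

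For the inverse we use a standard argument (compare [8]). Put $S=1-A^*A/\|A\|^2$, so that $\|S\|\le\theta<1$. Splitting powers in halves gives $[S^n]_r\le C n^{c_r}\theta^{n-1}[S]_r$. Now sum the series $A^{-1}=\|A\|^{-2}\sum_{n\ge0} S^nA^*$. ∎

**Proposition 3.2.** *Let $Z_0\in\mathcal H$ be smooth. Let $\mathcal K$ be a family of $C^2$ maps from a ball $\mathcal N_0$ about $Z_0$ into $\mathcal H$. Assume, uniformly in $\Phi\in\mathcal K$, that $D\Phi$, $(D\Phi)^{-1}$ and $D^2\Phi$ are bounded, and that*
$$|\Phi(Z)|_r+[D\Phi(Z)]_r\le C_r(1+|Z|_{r+3})\tag{3.2}$$
*for every $r$ and every smooth $Z\in\mathcal N_0$ with $|Z-Z_0|_3\le1$.*

*Then there are a Borel probability measure $\mu$, supported in an arbitrarily small ball about $Z_0$, and a finite Borel measure $\bar\mu$ on $\mathcal H$, with the following properties.*

*(a) $\Phi_*\mu\le\bar\mu$ for every $\Phi\in\mathcal K$.*

*(b) Let $y$ be a $C^1$ map into $\mathbb R^2$ with surjective derivative at a point $Z_\sharp$. Then every sufficiently small ball $O$ about $Z_\sharp$ satisfies $\bar\mu(O\cap\{|y|<\delta\})\le C\delta^2$ for all $\delta>0$.*

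*Proof.* The construction is a Nash–Moser iteration in which both a point and a linear frame are randomized.

*Step 1: the measures.* Put $\ell_{i+1}=\ell_i^{3/2}$ and $\delta_i=\ell_i^{-\nu-1}$, so that $\delta_{i+1}=\delta_i^{3/2}$. The number $\ell_0$ will be large. Constants in Steps 1 and 2 do not depend on $\ell_0$, $i$ or $\Phi$. Let
$$Q_i=\{(\zeta,\Theta)\in V_{\ell_i}\times\mathcal P_{\ell_i}:\ \|\zeta\|\le\delta_i^{19},\ \|\Theta\|\le\delta_i^{11}\},\qquad Q_i'=(1+2\delta_i)Q_i .$$
Given a starting pair and inputs $(\zeta_i,\Theta_i)$, define
$$Z_{i+1}=Z_i+A_i\zeta_i,\qquad A_{i+1}=A_i(1+\Theta_i).\tag{3.3}$$

Let $\mu$ be the law of $\lim Z_i$ for the starting pair $(Z_0,1)$ and independent inputs uniform in $Q_i$. For $\Psi\in\mathcal K$, let $\mu_\Psi$ be the corresponding law for the starting pair $(\Psi(Z_0),D\Psi(Z_0))$ and independent inputs uniform in $Q_i'$. We mark sequences of this second kind with primes.

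For either kind, $A_i^{\pm1}$ is bounded, and (3.1) gives
$$[A_{i+1}]_r\le(1+C_r\delta_i^{11})[A_i]_r+C_r\ell_i^r\delta_i^{11},\qquad |Z_{i+1}-Z_i|_r\le C_r([A_i]_r+\ell_i^r)\delta_i^{19}.$$
Since $\ell_{i-1}=\ell_i^{2/3}$, it follows that
$$|Z_i|_r+[A_i^{\pm1}]_r\le C_r\ell_i^{2r/3},\qquad [A_i^{\pm1}]_3\le C,\qquad |Z_i-Z_0|_3\le C\delta_0.\tag{3.4}$$
In particular, $\mu$ is supported as close to $Z_0$ as we wish.

*Step 2: $\Phi$ acts by small translations of the inputs.* Fix $\Phi\in\mathcal K$ and an unprimed sequence. We construct a primed sequence for which
$$e_i=A_i'^{-1}(\Phi(Z_i)-Z_i'),\qquad E_i=A_i'^{-1}D\Phi(Z_i)A_i-1$$
satisfy
$$\|e_i\|\le\delta_i^{20},\qquad\|E_i\|\le\delta_i^{12}.\tag{3.5}$$

By (3.2), the pairs $(\Phi(Z_0),D\Phi(Z_0))$ form a totally bounded set in norm. So once $\ell_0$ is fixed, there is a finite set $\mathcal K_0\subset\mathcal K$ such that each $\Phi$ satisfies (3.5) at $i=0$ for some $\Psi\in\mathcal K_0$.

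Suppose (3.5) holds at step $i$. By (3.1), (3.2) and (3.4),
$$\operatorname{dist}(e_i,V_{\ell_i})+\operatorname{dist}(E_i,\mathcal P_{\ell_i})\le C_r\ell_i^{2-r/3}<\delta_i^{31},$$
provided we fix $r$ large and then take $\ell_0$ large. Choose, measurably, $\hat e_i\in V_{\ell_i}$ and $\hat E_i\in\mathcal P_{\ell_i}$ within $\delta_i^{31}$ of $e_i$ and $E_i$. Set
$$(\zeta_i',\Theta_i')=(\zeta_i+\hat e_i,\ \Theta_i+\hat E_i)\in Q_i'.$$
Taylor's formula gives
$$\Phi(Z_{i+1})-Z_{i+1}'=A_i'(e_i-\hat e_i+E_i\zeta_i)+O(\delta_i^{38}),$$
$$D\Phi(Z_{i+1})A_{i+1}-A_{i+1}'=A_i'(E_i-\hat E_i+E_i\Theta_i)+O(\delta_i^{19}).$$
Thus $\|e_{i+1}\|\le C\delta_i^{31}\le\delta_{i+1}^{20}$ and $\|E_{i+1}\|\le C\delta_i^{19}\le\delta_{i+1}^{12}$. This proves (3.5) for all $i$, and hence $\Phi(\lim Z_i)=\lim Z_i'$.

*Step 3: proof of (a).* The translation $(\hat e_i,\hat E_i)$ depends only on inputs of index less than $i$. Given those inputs, $(\zeta_i',\Theta_i')$ is uniform on a translate of $Q_i$ inside $Q_i'$. The law of the primed inputs is therefore at most $C_*$ times the product of the uniform laws on the $Q_i'$, where
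$$C_*=\prod_i(1+2\delta_i)^{\ell_i^\nu}\le\exp\Big(2\sum_i\ell_i^{-1}\Big)<\infty .$$
So $\Phi_*\mu\le C_*\mu_\Psi$. Take $\bar\mu=C_*\sum_{\Psi\in\mathcal K_0}\mu_\Psi$.

*Step 4: proof of (b).* It suffices to treat one $\mu_\Psi$. Choose smooth $\xi_1,\xi_2$ that $Dy(Z_\sharp)$ maps to the standard basis of $\mathbb R^2$. By (3.1) and (3.4), there are uniformly bounded $\tilde\xi_k\in V_{\ell_i}$, depending on $A_i'$, with $\|A_i'\tilde\xi_k-\xi_k\|\le C\ell_i^{-3}$. Fix $i$ so large, and $O$ so small, that the matrix with columns $Dy(Z)A_i'\tilde\xi_k$ is within $1/2$ of the identity for all $Z\in O$.

Condition on all inputs except $\zeta_i'$. By (3.3), the limit point is a constant plus $A_i'\zeta_i'$. On each plane parallel to $\tilde\xi_1,\tilde\xi_2$, the values of $\zeta_i'$ leading into $O$ form a convex set. Those leading into $O\cap\{|y|<\delta\}$ therefore form a set of diameter at most $C\delta$. Fubini's theorem gives (b). ∎

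## 4. Finitely many excited modes

**Definition.** A datum $U_0$ is *regular of order $N$* if $I_j(U_0)=0$ for $j>N$, and (A) has a corresponding solution $(b,v)\in C([0,t_+);H^s)$ such that:

- **(R1)** the spectrum of $L_{b(t)}$ is simple for every $t$;
- **(R2)** every zero of every function $t\mapsto f_{jkl}(b(t))$ is simple;
- **(R3)** either $t_+=\infty$, or $\|(b,v)\|_s$ is unbounded on $[0,t_+)$.

The goal of this section is to prove that regular data are dense.

Fix $N$ and $I_1,\dots,I_N\ge0$. Put $I_j=0$ for $j>N$, and write $K=K_N(b)$. Also fix a positive nonconstant trigonometric polynomial $b_\circ$.

### 4.1. Lagrangian form

As in Ebin and Marsden [6], we turn (A) into an ODE. Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\mathbb P=1-\mathbb Q$, where $\Delta^{-1}$ vanishes on constants. For $z\notin\{\lambda_j\}$ put
$$R_z=-\nabla(L_b-z)^{-1}\operatorname{div}=(\mathbb Qb\mathbb Q+z\Delta^{-1}\mathbb Q+\mathbb P)^{-1}\mathbb Q.\tag{4.1}$$
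Put also $\mathsf B(f,g)=\mathbb P(f\nabla g)=-\mathbb P(g\nabla f)$. In components,
$$\mathsf B(f,g)_i=\Pi(f\partial_ig)+\Delta^{-1}\sum_k\partial_k(\partial_kf\,\partial_ig-\partial_if\,\partial_kg),\tag{4.2}$$
so $\mathsf B$ maps $H^s\times H^s$ to $H^s$.

Let $\mathcal O\subset\mathcal H$ be the open set of pairs $Z=(X-\mathrm{id},W)$ for which $X$ is a diffeomorphism of $\mathbb T^d$. It need not preserve volume. Define
$$b=b_\circ\circ X^{-1},\qquad m=W\circ X^{-1},\qquad v=bm-bR_0(bm).$$
Then $\operatorname{div}v=0$, and $m-v/b$ is a gradient. The map $Z\mapsto(b,v)$ is continuous into $H^s$.

On $\mathcal O_N=\{Z\in\mathcal O:\lambda_1(b)<\dots<\lambda_{N+1}(b)\}$ consider
$$\dot X=v\circ X,\qquad \dot W=\Big(\mathsf B(b^{-1},\tfrac12|v|^2)-\sum_i\mathsf B(m_i,v_i)+\mathsf B(K_N(b),b)\Big)\circ X.\tag{4.3}$$
The operator $m\mapsto\partial_tm+v\cdot\nabla m+\sum m_i\nabla v_i$ maps gradients to gradients. Hence solutions of (4.3) give solutions of (A).

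The map $Z\mapsto b$ is $C^1$ into $C^0$. Its derivative in the direction $\delta X=\xi\circ X$ is $-\xi\cdot\nabla b$, and $\nabla b\ne0$ almost everywhere. So the maps $y$ in the definition of a thin set pull back to local $C^1$ submersions. Since $\mathcal H$ is separable, the preimage of a thin set lies in countably many $C^1$ submanifolds of codimension two.

The next lemma confines the singularity of (4.3) to finitely many scalar coefficients.

**Lemma 4.1.** *Every $Z_*\in\mathcal O$ is the centre of a ball $\mathcal N\subset\mathcal O$ such that, on $\mathcal N\cap\mathcal O_N$, equation (4.3) reads*
$$\dot Z=\mathcal V_0(Z)+\sum_{a=1}^pc_a(X)\mathcal V_a(Z),$$
*with the following properties.*

*(i) The scalars $c_a$ are bounded and $C^1$ on $\mathcal N\cap\mathcal O_N$.*

*(ii) The fields $\mathcal V_a$ are smooth on all of $\mathcal N$, and bounded together with two derivatives. For $a\ge1$, $\mathcal V_a$ depends only on $X$ and has zero $X$-component.*

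*(iii) The fields are also smooth on each $\mathcal N\cap H^{s+r}$. For smooth $Z\in\mathcal N$,*
$$\|\mathcal V_a(Z)\|_{s+r}\le C_r(1+\|Z\|_{s+r}),\qquad [D\mathcal V_a(Z)]_r\le C_r(\|Z\|_{s+2})\,(1+\|Z\|_{s+r+2}).$$

*Proof.* At $Z_*$, choose $n\ge N$ with $\lambda_n<\lambda_{n+1}$, and a contour $\Gamma$ enclosing exactly $\lambda_1,\dots,\lambda_n$. Choose trigonometric vector fields $h_i$ such that
$$g_i=\frac1{2\pi\mathrm i}\oint_\Gamma R_zh_i\,dz,\qquad 1\le i\le n,$$
form a basis of $\operatorname{span}(\nabla\phi_1,\dots,\nabla\phi_n)$ at $Z_*$. They remain a basis nearby, with uniformly invertible Gram matrix. Hence $K_N=\sum c_{ik}\,g_i\cdot g_k$, with coefficients as in (i). Let the $\mathcal V_a$, $a\ge1$, be the fields $(0,\mathsf B(g_i\cdot g_k,b)\circ X)$. Let $\mathcal V_0$ be the rest of (4.3).

For an operator $A$ write $A_Xf=(A(f\circ X^{-1}))\circ X$. Then $\nabla_X=(DX)^{-T}\nabla$ and $\Pi_Xf=\Pi(f\det DX)$. So $(\Delta+\Pi)_X:H^s\to H^{s-2}$ is invertible and smooth in $X$. Since
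$$\partial^\alpha\Delta^{-1}=(\Delta+\Pi)^{-1}(1-\Pi)\partial^\alpha,$$
the operators $(\partial^\alpha\Delta^{-1})_X$, $|\alpha|\le2$, are smooth functions of $X$ with values in $\mathcal L(H^s)$. By (4.1) and (4.2), $(R_z)_X$ and the conjugate of $\mathsf B$ are smooth in $X$ as well. Finally, $b\circ X=b_\circ$, and $h_i\circ X$ is smooth in $X$. This proves (ii) after shrinking $\mathcal N$. The same argument applies in $H^{s+r}$.

The first estimate in (iii) follows from (4.2) and the standard tame estimates for products, composition, inversion of diffeomorphisms and elliptic equations. The elliptic estimate has the form
$$\|R_zh\|_{s+r}\le C_r(\|h\|_{s+r}+\|b\|_{s+r}\|h\|_s).$$

For the second estimate, write $\mathcal V_a=\mathcal F(b,m)\circ X$. In the direction $(\xi\circ X,\eta\circ X)$,
$$\delta\mathcal V_a=\big(\xi\cdot\nabla\mathcal F+D\mathcal F(b,m)(-\xi\cdot\nabla b,\ \eta-\xi\cdot\nabla m)\big)\circ X .$$
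The derivative $D\mathcal F$ is computed from
$$\delta R_z=-R_z\,\delta b\,R_z,\qquad \delta\mathsf B(f,g)=\mathbb P(\delta f\,\nabla g-\delta g\,\nabla f).$$
No derivative falls on $\xi$ or $\eta$. Thus $D\mathcal V_a$ is built by finitely many sums, products and integrals over $\Gamma$ from $\mathbb P_X$, $(R_z)_X$ and multiplication operators. The multipliers have $H^{s+r}$ norms at most $C_r(1+\|Z\|_{s+r+1})$.

It remains to estimate $\mathbb P_X$ and $(R_z)_X$. For $|\alpha|\le2$, the operator $(\partial^\alpha)_X\Lambda^{-1}$ is a sum of generators multiplied by coefficients that involve at most two derivatives of $X$. It therefore satisfies the required bound, as does $\Pi_X$. Apply (3.1) first to
$$(\partial^\alpha\Delta^{-1})_X=(\partial^\alpha)_X\Lambda^{-1}\big((\Delta+\Pi)_X\Lambda^{-1}\big)^{-1}(1-\Pi_X),$$
and then to the conjugate of (4.1). A last application of (3.1) proves (iii). ∎

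In particular, (4.3) has a $C^1$ local flow $\mathcal S_t$ on $\mathcal O_N$. Its forward lifespan $t_+(Z)$ is lower semicontinuous.

### 4.2. Avoiding crossings

**Lemma 4.2.** *For each $Z_*\in\mathcal O$ there are $\tau>0$ and a ball $\mathcal N'$ about $Z_*$ such that $\{t_+\ge\tau\}$ is dense in $\mathcal N'\cap\mathcal O_N$.*

*Proof.* Take $\mathcal N$ from Lemma 4.1, and let $\mathcal N'$ have half its radius. Extend the $c_a$ by zero outside $\mathcal O_N$, and let $c_*\ge1$ bound them.

Let $\mathcal K$ consist of all finite compositions of flows of fields $\sum_{a=0}^p\theta_a\mathcal V_a$, with constants $|\theta_a|\le c_*$ and total time at most $2\tau$. For small $\tau$, these flows keep $\mathcal N'$ inside a closed ball contained in $\mathcal N$. So does $\mathcal S_t$ for $t\le\tau$, as long as it is defined.

Fix a smooth $Z_0\in\mathcal N'\cap\mathcal O_N$. Apply Gronwall's inequality to the flows in $\mathcal K$ and to their linearizations, using Lemma 4.1 and (3.1). This verifies the hypotheses of Proposition 3.2. Take $\mu,\bar\mu$ from that proposition, with $\mu$ supported in $\mathcal N'\cap\mathcal O_N$ and as near $Z_0$ as we wish.

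We claim that for every open set $G$ and every $0<t\le\tau$,
$$\mu\{Z:\ t_+(Z)>t,\ \mathcal S_tZ\in G\}\le\bar\mu(G).\tag{4.4}$$
Choose finitely valued Borel functions $c_a^n(X)$, bounded by $c_*$ and within $1/n$ of $c_a$. Put
$$\mathsf k_n(Z)=Z+\frac tn\sum_{a\ge1}c_a^n(X)\mathcal V_a(Z),\qquad \mathsf S_n=\big(e^{(t/n)\mathcal V_0}\circ\mathsf k_n\big)^n .$$
The map $\mathsf k_n$ fixes $X$ and translates $W$ by a function of $X$. So $\mathsf k_n$ is injective, and hence so is $\mathsf S_n$.

There is a finite Borel partition $\{E_i\}$ of $\mathcal N'$ such that $\mathsf S_n$ agrees on $E_i$ with some $\Phi_i\in\mathcal K$. The Borel sets $\Phi_i(E_i)$ are disjoint by injectivity. Therefore
$$\mu(\mathsf S_n^{-1}G)\le\sum_i\bar\mu(G\cap\Phi_i(E_i))\le\bar\mu(G).$$
If $t_+(Z)>t$, the coefficients $c_a$ are Lipschitz near the compact orbit segment. The splitting scheme then converges: $\mathsf S_nZ\to\mathcal S_tZ$. Fatou's lemma gives (4.4).

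If $t_+(Z)<\tau$, the orbit is Lipschitz in time and converges to a point of $\mathcal N\setminus\mathcal O_N$. By Lemma 2.1(a), this set is covered by countably many sets $O\cap\{y=0\}$ to which Proposition 3.2(b) applies. Fix one of them.

Let $T_\delta(Z)$ be the time that the orbit spends in $O\cap\{|y|<\delta\}$ before $\min(\tau,t_+)$. By (4.4),
$$\int T_\delta\,d\mu\le C\tau\delta^2 .$$
Fatou's lemma gives $\liminf_{\delta\to0}T_\delta/\delta=0$ for $\mu$-almost every $Z$. But an orbit ending on $O\cap\{y=0\}$ before time $\tau$ has $\liminf T_\delta/\delta>0$, because its speed is bounded. Hence $t_+\ge\tau$ holds $\mu$-almost surely. Since smooth points $Z_0$ are dense, the lemma follows. ∎

**Proposition 4.3.** *For a residual set of $Z\in\mathcal O_N$, the maximal solution of (4.3) satisfies (R1)–(R3).*

*Proof.* The map $(Z,t)\mapsto\mathcal S_tZ$ is a $C^1$ submersion on its open domain. Consider the preimage of a $C^1$ submanifold of codimension one or two. Its projection to the variable $Z$ is Fredholm, of index $0$ or $-1$ respectively. By the Sard–Smale theorem [16], a generic orbit is transversal to the submanifold in the first case and misses it in the second.

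Apply this to the countably many submanifolds covering the thin sets of Lemma 2.1. Apply it also to the hypersurfaces on which $\lambda_j,\lambda_k,\lambda_l$ are simple, $f_{jkl}=0$ and $Df_{jkl}\ne0$. This gives (R1) and (R2).

A lower semicontinuous function is continuous on a residual set. Let $Z$ be a continuity point of $t_+$. Suppose that $t_+=t_+(Z)$ is finite and that $(b,v)$ stays bounded in $H^s$.

Then the flow $X$ of $v$ is bounded in $H^s$, and $\det DX$ is independent of time. Also $K_N$ is bounded in $H^s$, so $\|\dot W\|_s\le C(1+\|W\|_s)$. Thus $\dot Z$ is bounded, and $\mathcal S_tZ$ converges to some $Z_*\in\mathcal O$ as $t\uparrow t_+$.

Take $\tau$ and $\mathcal N'$ from Lemma 4.2. Choose $t_1\ge0$ with $t_+-\tau/2<t_1<t_+$ and $\mathcal S_{t_1}Z\in\mathcal N'$. Since $\mathcal S_{t_1}$ is a local diffeomorphism, there are points arbitrarily near $Z$ with lifespan at least $t_1+\tau>t_++\tau/2$. This contradicts continuity at $Z$, and proves (R3). ∎

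**Corollary 4.4.** *Regular data are dense in $\mathcal X$.*

*Proof.* Approximate $b$ by a nonconstant trigonometric polynomial $b_\circ$, and then by some $b_\circ\circ X^{-1}$ with simple spectrum. This is possible because the preimage of a thin set is meagre. By (2.1), we may truncate the expansions of $q$ and $\psi$ at a large $N$, with small error in $H^s\times H^{s+1}$. Fix the resulting actions, and put $W=(v/b)\circ X$.

Now move $Z$ slightly into the residual set of Proposition 4.3. If $\omega_j'$ are the new frequencies, use the coefficients $(\omega_j'/\omega_j)^{1/2}q_j$ and $(\omega_j/\omega_j')^{1/2}\psi_j$ in the new eigenbasis. The actions are unchanged, so the resulting nearby datum is regular. ∎

## 5. Convergence at regular data

**Lemma 5.1.** *Let $(\bar b,\bar v)$ solve (A) on $[t_0,t_1]$ with $K=K_N(\bar b)$ and $\lambda_1(\bar b)<\dots<\lambda_{N+1}(\bar b)$. Let $(b,v)$ be bounded by $M$ in $H^s$ and solve the same equations with $K=K_N(b)+K'$. If*
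$$\delta=\|(b-\bar b,v-\bar v)(t_0)\|_0+\|K'\|_{L^\infty L^2}$$
*is small enough, then $\|(b-\bar b,v-\bar v)(t)\|_0\le C\delta$ on $[t_0,t_1]$. The constants depend only on $M$ and the reference solution.*

*Proof.* Put $\beta=b-\bar b$ and $w=v-\bar v$. Then $\partial_t\beta+v\cdot\nabla\beta=-w\cdot\nabla\bar b$. Modulo gradients,
$$\begin{aligned}b^{-1}(\partial_tw+v\cdot\nabla w)={}&-b^{-1}w\cdot\nabla\bar v-(b^{-1}-\bar b^{-1})(\partial_t\bar v+\bar v\cdot\nabla\bar v)\\&+(K-K_N(\bar b))\nabla b-\beta\nabla K_N(\bar b).\end{aligned}$$
While $\|\beta\|_0$ is small, interpolation makes $\beta$ small in $C^0$. Then (2.2), applied along the segment from $\bar b$ to $b$, gives $\|K_N(b)-K_N(\bar b)\|_0\le C\|\beta\|_0$. Gronwall's inequality for $\int(\beta^2+|w|^2/b)$ and a continuity argument finish the proof. ∎

**Proposition 5.2.** *Let $\bar U_0$ be regular of order $N$, with averaged solution $(\bar b,\bar v)$ on $[0,t_+)$. Let $\epsilon_n\to0$. Let $U_n$ be solutions of (E) with $\epsilon=\epsilon_n$, bounded in $L^\infty(0,T;H^s)$, with $U_n(0)\to\bar U_0$ in $H^s$. Then $T<t_+$ and, uniformly on $[0,T]$,*
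$$\|(b_n,v_n)-(\bar b,\bar v)\|_{s-1}+\sum_{j\le N}|I_j(U_n)-I_j(\bar U_0)|+\sum_{j>N}\omega_jI_j(U_n)\to0.\tag{5.1}$$

*Proof.* It suffices to treat $T<t_+$. Indeed, if $t_+\le T$, convergence on all shorter intervals would bound $(\bar b,\bar v)$ in $H^s$ on $[0,t_+)$, contrary to (R3). It also suffices to prove (5.1) along a subsequence of any given subsequence. We drop the index $n$.

*Step 1: slow variables.* Put $G=(u\cdot\nabla)v+b(u\cdot\nabla)\nabla\psi$. Since $D_tb=0$, the momentum equation is
$$\partial_tv+b\nabla(\partial_t\psi+\epsilon^{-1}q)+G=0.\tag{5.2}$$
Taking the divergence, and using $\operatorname{div}u=-L\psi$, we get
$$\begin{aligned}\partial_tq&=\epsilon^{-1}L\psi+\kappa qL\psi-u\cdot\nabla q,\\ \partial_t\psi&=-\epsilon^{-1}(q-\Pi q)+L^{-1}\operatorname{div}G.\end{aligned}\tag{5.3}$$
Thus the time derivative of $(b,v,\Pi q)$ is bounded in $H^{s-1}$. Along a subsequence, this triple converges in $C([0,T];H^{s-1})$. Call the limits of the first two components $(b_\infty,v_\infty)$.

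Multiplying the first equation of (5.3) by $\epsilon$ shows that $\psi\rightharpoonup0$. Divide (5.2) by $b$ and pass to the limit modulo gradients. We find that $(b_\infty,v_\infty)$ solves (A) with $K$ replaced by
$$K_\infty=\text{weak-}{*}\lim\tfrac12|\nabla\psi|^2 .$$

Convergence (5.1) holds at $t=0$. Let $t_1$ be the supremum of the $t\le T$ for which it holds uniformly on $[0,t]$. Then $(b_\infty,v_\infty)=(\bar b,\bar v)$ at $t_1$. So $b_\infty$ and $\bar b$ are $C^1$ curves in $C^0$ with the same value and the same derivative at $t_1$.

Only finitely many $l$ can satisfy $f_{jkl}=0$ with $j,k\le N$. Hence (R1) and (R2) give a compact interval $J$, a neighbourhood of $t_1$ in $[0,T]$, on which
$$\lambda_1(b_\infty)<\dots<\lambda_{N+1}(b_\infty),\qquad f_{jkl}(b_\infty(t))\ne0\quad(j,k\le N,\ l\ge1,\ t\ne t_1).\tag{5.4}$$
Convergence (5.1) holds at the left endpoint $t_0$ of $J$. We prove that it holds uniformly on $J$, which will complete the proof.

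On $J$, choose $\phi_1,\dots,\phi_N$ to depend smoothly on $b$. Put $a_j=q_j+\mathrm i\omega_j\psi_j$, so that $I_j=|a_j|^2/(2\omega_j)$. Let $q_h,\psi_h$ be the components of $q,\psi$ in the modes $j>N$. Since $\partial_tb$ is bounded, (5.3) gives
$$\epsilon\dot a_j=-\mathrm i\omega_ja_j+O(\epsilon),\qquad \epsilon\partial_tq_h=L\psi_h+O(\epsilon),\qquad \epsilon\partial_t\psi_h=-q_h+O(\epsilon),\tag{5.5}$$
where the last two errors are measured in $L^2$.

A *monomial* $\mathfrak m$ means a product of factors $a_j,\overline{a_j}$ with $j\le N$. It satisfies $\epsilon\dot{\mathfrak m}=-\mathrm i\Omega\mathfrak m+O(\epsilon)$, where $\Omega$ is the corresponding signed sum of frequencies. Its weak limits vanish wherever $\Omega_\infty=\lim\Omega$ is nonzero. So by (5.4),
$$\mathfrak m\rightharpoonup0\quad\text{if }1\le\deg\mathfrak m\le3\text{ and }\mathfrak m\text{ is not of the form }|a_j|^2.\tag{5.6}$$

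We also have
$$\mathfrak m\,(q_h,\psi_h)\rightharpoonup0\quad\text{if }0\le\deg\mathfrak m\le2.\tag{5.7}$$
Indeed, by (5.5) any weak limit $(Q,\Psi)$ satisfies $Q=-\mathrm i\Omega_\infty\Psi$ and $L_{b_\infty}\Psi=\Omega_\infty^2\Psi$. Moreover $\Psi$ lies in the span of the modes $l>N$. By (5.4), for almost every $t$ we have $|\Omega_\infty|\ne\omega_l(b_\infty)$ for all $l>N$. Hence $\Psi=Q=0$.

*Step 2: the high modes stay unexcited.* Let
$$E_h=\sum_{j>N}\omega_jI_j=\tfrac12\int(q_h^2+b|\nabla\psi_h|^2).$$
The terms of order $1/\epsilon$ cancel in its derivative, leaving
$$\begin{aligned}\dot E_h={}&\int q_h(\kappa qL\psi-u\cdot\nabla q)-\int G\cdot\nabla\psi_h-\frac12\int(u\cdot\nabla b)|\nabla\psi_h|^2\\&-\sum_{j\le N}\int\big(q_jq_h\dot\phi_j+\psi_jb\nabla\psi_h\cdot\nabla\dot\phi_j\big).\end{aligned}$$
Here $\dot\phi_j=-D\phi_j(b)(u\cdot\nabla b)$ is linear in $u$. Substitute
$$q=\Pi q+\sum_{j\le N}q_j\phi_j+q_h,\qquad \psi=\sum_{j\le N}\psi_j\phi_j+\psi_h,\qquad u=v+b\nabla\psi .$$
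Every resulting term has at least one high factor.

A term with exactly one high factor has the form $\mathfrak m\int(q_hF_1+\nabla\psi_h\cdot F_2)$. Here $\deg\mathfrak m\le2$, and $F_1,F_2$ depend only on $(b,v,\Pi q)$ and converge in $C(J;L^2)$. By (5.7), its time integrals tend to zero. The convergence is uniform because the integrands are bounded.

Terms with at least two high factors are $O(E_h)$ by Hölder's inequality and (2.2), with three exceptions. Two of these are
$$\int q_h\,u\cdot\nabla q_h\qquad\text{and}\qquad\int b\,\big((u\cdot\nabla)\nabla\psi_h\big)\cdot\nabla\psi_h ,$$
which are $O(E_h)$ after integration by parts. For the third, (5.5) gives
$$\kappa\int q\,q_hL\psi_h=\frac{\kappa\epsilon}2\frac d{dt}\int q\,q_h^2-\frac\kappa2\int(\epsilon\partial_tq)\,q_h^2+O(\epsilon),$$
and $\epsilon\partial_tq$ is bounded in $L^\infty$. Altogether,
$$E_h(t)\le E_h(t_0)+C\int_{t_0}^tE_h+o(1).$$
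So $E_h\to0$ uniformly on $J$. By interpolation, $(q_h,\nabla\psi_h)\to0$ in $C(J;H^{s-1})$.

*Step 3: the low actions are conserved.* For $j\le N$, (5.3) gives
$$\dot q_j=\epsilon^{-1}\lambda_j\psi_j+P_j,\qquad \dot\psi_j=-\epsilon^{-1}q_j+P_j',$$
where
$$P_j=\int(\kappa qL\psi-u\cdot\nabla q)\phi_j+\int q\dot\phi_j,\qquad P_j'=-\lambda_j^{-1}\int G\cdot\nabla\phi_j+\int\psi\dot\phi_j .$$
Hence
$$\dot I_j=\omega_j^{-1}q_jP_j+\omega_j\psi_jP_j'-\frac{\dot\omega_j}{2\omega_j^2}\operatorname{Re}(a_j^2).$$
By Step 2, this equals $o(1)$ plus a sum of monomials of degree at most three with uniformly convergent coefficients. Each monomial contains $a_j$ or $\overline{a_j}$. By (5.6), only $|a_j|^2$ can survive in the weak limit.

Neither $\operatorname{Re}(a_j^2)$ nor $q_j\psi_j=\operatorname{Im}(a_j^2)/(2\omega_j)$ contributes to $|a_j|^2$. It remains to compute two coefficients in the parts of $P_j$ and $P_j'$ that are linear in the acoustic variables. We use $\int\dot\phi_j=\int\phi_j\dot\phi_j=0$. The coefficient of $q_j$ in $P_j$ is $-\int\phi_j\,v\cdot\nabla\phi_j=0$. The coefficient of $\psi_j$ in $P_j'$ is
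$$-\lambda_j^{-1}\int b\nabla\phi_j\cdot\nabla(v\cdot\nabla\phi_j)=-\int\phi_j\,v\cdot\nabla\phi_j=0 .$$
Thus $\dot I_j$ is bounded and tends weakly to zero. It follows that $I_j\to I_j(\bar U_0)$ uniformly on $J$.

*Step 4: identification of the limit.* By (5.6) and Step 3, for $j,k\le N$,
$$\psi_j\psi_k\rightharpoonup\delta_{jk}\,I_j(\bar U_0)/\omega_j(b_\infty).$$
Together with Step 2, this gives $K_\infty=K_N(b_\infty)$ on $J$. Lemma 5.1 with $\delta=0$ yields $(b_\infty,v_\infty)=(\bar b,\bar v)$ on $J$. So (5.1) holds uniformly on $J$. ∎

## 6. Proof of Theorem 1

**The generic set.** Fix a rational $T>0$ and positive integers $M,n$. Let $\bar U_0\in\mathcal U_{T,M}$ be regular, with averaged solution $(\bar b,\bar v)$.

Arguing by contradiction with Proposition 5.2, we find $\epsilon_0>0$ and an open neighbourhood $\mathcal W\subset\mathcal U_{T,M}$ of $\bar U_0$, of diameter at most $1/n$, with the following property. Every solution of (E) with data in $\mathcal W$ and $\epsilon\le\epsilon_0$ satisfies, on $[0,T]$,
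$$\|(b,v)-(\bar b,\bar v)\|_{s-1}+\sum_j|I_j(U)-I_j(\bar U_0)|\le1/n,\tag{6.1}$$
$$\lambda_{j+1}(b)-\lambda_j(b)\ge\tfrac12\big(\lambda_{j+1}(\bar b)-\lambda_j(\bar b)\big)>0\qquad(j\le n).\tag{6.2}$$

After shrinking $\mathcal W$ we may also assume:

**(∗)** Every solution of (A) on $[0,T]$ that is bounded by $n$ in $H^s$, with data and actions taken from some $U_0\in\mathcal W$, stays within $1/n$ of $(\bar b,\bar v)$ in $L^2$.

To see this, note that $\||\nabla\phi_j|^2\|_0\le C\omega_j^{s+1}$ by (2.1). Also $\omega_j(b(t))\simeq\omega_j(b_0)$ by the min–max principle. So Lemma 5.1 applies with
$$\|K'\|_0\le C\sum_j\omega_j(b_0)^s|I_j(U_0)-I_j(\bar U_0)|.$$
By (2.1), the right side tends to zero as $U_0\to\bar U_0$.

Let $\mathcal G_{T,M,n}$ be the union of the sets $\mathcal W$ over all regular $\bar U_0\in\mathcal U_{T,M}$. It is open, and by Corollary 4.4 it is dense in $\mathcal U_{T,M}$. Baire's theorem shows that
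$$\mathcal G_1=\bigcap_{T,M,n}\Big(\mathcal G_{T,M,n}\cup\big(\mathcal X\setminus\overline{\mathcal U_{T,M}}\big)\Big)$$
is a dense $G_\delta$ set.

**Proof of (a) and (b).** Let $U_0\in\mathcal G_1$. It suffices to treat rational $T<T^*(U_0)$. Choose an integer $M$ with $U_0\in\mathcal U_{T,M}$. For each $n$, the point $U_0$ lies in a neighbourhood $\mathcal W_n$ of a regular datum $\bar U_{0,n}$, as above.

If $U_0^\epsilon\to U_0$, then $U_0^\epsilon\in\mathcal W_n$ for small $\epsilon$. By (6.1), both $(b^\epsilon,v^\epsilon)$ and $(\bar b_n,\bar v_n)$ are Cauchy in $C([0,T];H^{s-1})$, with the same limit $(b,v)$. In particular, this limit does not depend on the family $U_0^\epsilon$. By (6.2), the spectrum of $L_{b(t)}$ is simple for every $t$.

Apply (6.1) to $U^\epsilon(t)$, and to $U_0$ at time zero. This gives the convergence of the actions. Convergence in $H^\sigma$ follows by interpolation, and $u^\epsilon\rightharpoonup v$ because $\psi^\epsilon\rightharpoonup0$.

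Now pass to the limit in (A) along $(\bar b_n,\bar v_n)$. Each term of the series for $K$ converges in $C([0,T];L^1)$, since the limiting spectrum is simple. By (2.1), the tail $j>m$ has $L^1$ norm at most
$$C\sum_{j>m}\omega_jI_j(\bar U_{0,n})\le C/\lambda_m(b_0),\tag{6.3}$$
uniformly for large $n$. So $(b,v)$ solves (A). By (∗), any other solution is within $1/n$ of $(\bar b_n,\bar v_n)$ for all large $n$, and therefore equals $(b,v)$.

**Proof of (c).** Where $\lambda_1$ is simple, put $g=|\nabla\phi_1|^2$ and $\Xi(b)=\mathbb P(g\nabla b)$. We claim that $\Xi$ does not vanish identically on any open set.

Suppose it does, and choose $b$ in that set with $\nabla b\ne0$ almost everywhere. Then $\nabla g$ is parallel to $\nabla b$. For $\beta_n=\cos(n\xi\cdot x)$, formula (2.3) gives
$$0=D\Xi(b)\beta_n=-\mathbb P\Big(\beta_n\big(2b^{-1}(e\cdot\nabla\phi_1)^2\nabla b+\nabla g\big)\Big)+o(1)\quad\text{in }L^2 .$$
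For a fixed vector field $F$ we have $\mathbb P(\beta_nF)=\beta_n(1-e\otimes e)F+o(1)$. Hence $2b^{-1}(e\cdot\nabla\phi_1)^2\nabla b+\nabla g$ is parallel to $e$. By continuity this holds for every unit vector $e$.

Take a point where $\nabla b\ne0$ and $\nabla\phi_1\ne0$. There the vector above must vanish for every $e$ not parallel to $\nabla b$. So $(e\cdot\nabla\phi_1)^2$ is independent of $e$, which is impossible for $d\ge2$. This proves the claim.

Data with simple spectrum form a dense $G_\delta$ set. On this set $U_0\mapsto K\in L^1$ is continuous, by the tail bound (6.3). So the condition $\mathbb P(K\nabla b_0)\ne0$ defines a relatively open subset $\mathcal G_2$. It is dense: first arrange $\Xi(b_0)\ne0$, and then change $I_1$ slightly if necessary. Take $\mathcal G=\mathcal G_1\cap\mathcal G_2$. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Let $b_0=2+\cos x_2$. Let $f(x_2)$ be a periodic eigenfunction of $-(b_0f')'+b_0f=\lambda f$. Then $f\cos x_1$ and $f\sin x_1$ lie in the $\lambda$-eigenspace of $L_{b_0}$, which therefore has dimension $m\ge2$. Put
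$$F=|\nabla(f\cos x_1)|^2-|\nabla(f\sin x_1)|^2=(f'^2-f^2)\cos2x_1 .$$
Near a maximum of $|f|$ we have $f'^2\ne f^2$, so $F\nabla b_0$ has nonzero curl. Thus $v_0=\mathbb P(F\nabla b_0)\ne0$, and $\beta=-v_0\cdot\nabla b_0$ satisfies $\int\beta F\ne0$.

It follows that the form $\phi\mapsto\int\beta|\nabla\phi|^2$ is not scalar on the eigenspace. Let $\sigma_1\le\dots\le\sigma_m$ be its eigenvalues. After changing the sign of $v_0$ if necessary, $\sigma_m$ has multiplicity $p\le m/2$, so that $\sigma_p<\sigma_m$. Let $q_0$ be a unit eigenvector for $\sigma_m$. Set $U_0=(q_0,v_0,b_0)$ and fix $0<T<T^*(U_0)$.

Let $J^+$ be the top $p$ indices of the eigenvalue cluster, and $J^-$ the bottom $p$. Consider the data $(q_0,v_0,b_0\pm\delta\beta)$. By first-order perturbation theory, as $\delta\downarrow0$,
$$\sum_{j\in J^\pm}I_j\to\frac1{2\sqrt\lambda},\qquad \sum_{j\notin J^\pm}\omega_jI_j\to0 .$$
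For each small $\delta$ the group $J^\pm$ is spectrally isolated, so both sums are continuous near that datum. Corollary 4.4 gives regular data $\bar U^\pm_{0,n}\to U_0$ with the same limiting properties.

By Proposition 5.2, their averaged solutions are uniformly bounded in $H^s$ on $[0,T]$. Along subsequences they converge in $C([0,T];H^{s-1})$ to limits $(b^\pm,v^\pm)$, and their actions converge to numbers $I_j^\pm$. By the same proposition, $(b^\pm,v^\pm)$ are also the limits of the solutions of (E) with data $\bar U_{0,n}^\pm$ and suitable distinct $\epsilon_n^\pm\to0$. Use these data for $\epsilon=\epsilon_n^\pm$, and $U_0$ for all other $\epsilon$.

Regular solutions of (A) conserve $\frac12\int|v|^2/b+\sum I_j\omega_j(b)$, because
$$\frac d{dt}\frac12\int\frac{|v|^2}b=\int K\,v\cdot\nabla b=-\frac d{dt}\sum I_j\omega_j .$$
Hence $\frac12\int|v^\pm|^2/b^\pm+\sum_{j\in J^\pm}I_j^\pm\omega_j(b^\pm)$ is constant in time.

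For both signs, $b^\pm(t)=b_0+t\beta+o(t)$ in $C^0$. So for $t\downarrow0$ the $i$-th eigenvalue of the cluster is $\lambda+t\sigma_i+o(t)$. The initial slope of the kinetic energy is therefore $-\sigma_m/(4\lambda)$ for the sign $+$, and at least $-\sigma_p/(4\lambda)$ for the sign $-$. The two limits thus differ on every initial time interval. ∎

**Proof of Theorem 3.** By Lemma 2.1 and §4.1, the $Z\in\mathcal O$ with a crossing or a resonance form a meagre set. Together with truncation, this gives the density statement.

Suppose $I_j(U_0)=0$ for $j>N$. Since $\partial_tb^\epsilon$ is bounded, there is $T_0>0$ such that every subsequential limit satisfies (5.4) on all of $J=[0,T_0]$. The derivative $\partial_tH^\epsilon$ is bounded in $H^{s-1}$, so $H^\epsilon$ joins the slow variables in Step 1 of Proposition 5.2. Its limit $B$ solves the stated induction equation, because $u^\epsilon\rightharpoonup v$.

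The only change in (5.2) and (5.3) is that $G$ acquires the term
$$-b\big(H\cdot\nabla H-\tfrac12\nabla|H|^2\big)+O(\epsilon).$$
This term converges in $C(J;L^2)$. It adds $B\cdot\nabla B$ to the limiting force, modulo a gradient. In Step 2 it adds a term with one high factor and $\mathfrak m=1$. In Step 3 it adds monomials of degree one. These vanish in the limit by (5.7) and (5.6).

So every subsequential limit solves the averaged MHD system with actions $I_j(U_0)$. Uniqueness follows as in Lemma 5.1, after adding $\|B-\bar B\|_0^2$ to the energy. The only new terms that differentiate a difference are
$$\int\big(B\cdot\nabla(B-\bar B)\big)\cdot w+\int(B\cdot\nabla w)\cdot(B-\bar B),$$
and their sum is zero since $\operatorname{div}B=0$. Hence the whole family converges. ∎
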